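\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\s}{\mathfrak s}
\renewcommand{\t}{\mathfrak t}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\OG}{\mathrm{OG}}
\newcommand{\IG}{\mathrm{IG}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\hstar}{\mathbin{\hat\star}}

\title{Symmetric rational curves on flag varieties, Langlands duality\\ and a twining formula in quantum cohomology}
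\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Rietsch's mirror of a flag variety \cite{Ri} is a function on an open part of a flag variety of the Langlands dual group. Outside the simply laced types these two varieties differ in general. Pech and Rietsch \cite{PR} worked out the case of the Lagrangian Grassmannian $\LG(m)$, whose mirror lives on the orthogonal Grassmannian $\OG(m,2m+1)$. Their formula has since been extended to all cominuscule spaces \cite{SW}, and the mirror theorem for small quantum connections is now known for minuscule spaces \cite{LT} and in general \cite{Ch2}. In these results the dual group appears only on the mirror side.

We show that Langlands duality is already present in the counting of curves, and that it governs the whole genus zero theory. Let $X=G/P$ be a simply laced flag variety with a diagram automorphism $\sigma$ of order $r$. Its fixed locus $Y$ is a flag variety of $G^\sigma$. Let $Y^\vee$ be the corresponding flag variety of the Langlands dual of $G^\sigma$. Every flag variety of type $B$, $C$, $F$ or $G$ arises as such a $Y^\vee$. Call a map $f:\P^1\to X$ \emph{symmetric} if
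\[
f(\zeta z)=\sigma f(z),\qquad \zeta=e^{2\pi i/r}.
\]
Counting symmetric maps makes $H^*(Y)$ a module over the big quantum cohomology of $X$. It is a twisted sector of the orbifold $[X/\langle\sigma\rangle]$. Our main result, Theorem~\ref{t:main}, says that \emph{this module is the big quantum cohomology of $Y^\vee$}, after a change of variables whose coefficients are themselves counts of symmetric curves. In particular these counts determine all genus zero Gromov--Witten invariants of $Y^\vee$. The theorem holds equivariantly and for every $\sigma$-stable $P$.

Here are two examples. For $X=\Gr(2,4)$ the fixed locus is the quadric $\LG(2)$, and $Y^\vee=\P^3$. The theorem gives the homomorphism from $QH^*(\Gr(2,4))$ onto $\Q[h,q]/(h^4-4q)$ with
\[
[X_1]\mapsto h,\qquad [X_2],[X_{11}]\mapsto \tfrac12h^2,\qquad [X_{21}]\mapsto\tfrac12h^3,\qquad [X_{22}]\mapsto q .
\]
At $q=0$ this is restriction to the quadric, but the target is the quantum ring of $\P^3$. The last formula says that one symmetric conic passes through a general point of $X$ and a general point of $Y$. For $X=\OG(m,2m+2)$ we have $Y=\OG(m,2m+1)$ and $Y^\vee=\LG(m)$, and we obtain
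\[
\langle\lambda,\mu,\nu\rangle^{\LG(m)}_d=2^{\ell(\lambda)+\ell(\mu)+\ell(\nu)-m-2d}\;\#\{f\}.
\]
Here $f$ runs over the symmetric maps of degree $d$ meeting three Schubert varieties at $1$, $0$ and $\infty$. So the space that carries the mirror of $\LG(m)$ is also the space on which these curves begin and end.

For small quantum cohomology the theorem gives a surjection
\[
QH^*(X)\longrightarrow QH^*(Y^\vee)
\]
that takes each Schubert class to a non-negative combination of Schubert classes times monomials in $q$. Its kernel is generated by the elements $\xi-\sigma^*\xi$ (Theorem~\ref{t:small}).

The model for these results is Jantzen's twining formula \cite{Ja}, which expresses the trace of $\sigma$ on a representation through a group dual to $G^\sigma$. Related phenomena appear in the ramified geometric Satake correspondence \cite{Zh}. The closest earlier result that we know is due to Braverman and Finkelberg \cite{BF}, who obtained non-simply laced $q$-Whittaker functions from symmetric based quasimaps to $G/B$. The abstract surjection of small quantum rings can be anticipated from Peterson's presentation, proved in \cite{Ch1}, by taking fixed points in the Peterson variety. That presentation does not address positivity, enumerative meaning or big quantum cohomology.

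The proof has two steps. We first compute the two-point invariants, adapting the method of Fulton and Woodward \cite{FW} and Buch and Mihalcea \cite{BM}. We then recover everything else from the action of one equivariant divisor class. This idea is due to Mihalcea \cite{Mi} for small quantum cohomology; for unfoldings see \cite{HM,HLYZZ}. We treat only genus zero and two twisted points, and we do not give a combinatorial rule for the counts.

\section{Background}

\subsection{Notation}

Cohomology has rational coefficients. Let $G$ be a simple, simply connected complex group of type $A$, $D$ or $E$, with a pinning whose Borel subgroup and maximal torus are $B\supset T$. Let $\sigma$ be an automorphism of order $r\in\{2,3\}$ preserving the pinning. Fix a proper $\sigma$-stable parabolic subgroup $P\supset B$, and let $o$ be the base point of $X=G/P$.

We recall some standard facts \cite{St}. The group $K=G^\sigma$ is connected and simple, with maximal torus $S=T^\sigma$. Its Weyl group $W$ is the fixed subgroup of the Weyl group of $G$. The fixed locus $Y=X^\sigma$ equals $K/P^\sigma$. No root of $G$ is trivial on $S$, so $X^S=X^T$ is finite. Write $\s\subset\t$ for the Lie algebras of $S\subset T$, and $W_P\subset W$ for the Weyl group of $P^\sigma$. Let $R$ be the root system of $K$, and $N\subset R$ the set of roots of the unipotent radical of $P^\sigma$.

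For $a\in R$, let $G_a$ be generated by the root subgroups of $G$ whose roots restrict to multiples of $a$. After conjugating $a$ to a simple root by $W$, one sees three possibilities. We attach a number $c_a$ to each.
\[
\begin{array}{c|c|c|c}
\text{type of }a& G_a&\text{action of }\sigma&c_a\\ \hline
\mathrm{I}&SL_2&\text{trivial}&1\\
\mathrm{II}&(SL_2)^r&\text{cyclic permutation}&r\\
\mathrm{III}&SL_3&\text{pinned involution}&4
\end{array}
\]
Type III occurs only for $G$ of type $A_{2n}$.

\subsection{The dual of the fixed locus}

Put $\hat a=c_aa$. For $a>0$ this is the restriction to $\s$ of the sum of the positive roots of $G_a$. If $\alpha$ is a root of $G$ restricting to $a$, put
\[
\hat a^\vee=\frac1r\sum_{j=0}^{r-1}\sigma^j\alpha^\vee\in\s .
\]
Then $\langle\hat a,\hat a^\vee\rangle=2$, and the invariant form on $\t$ identifies $\hat a^\vee$ with $a$. So the $\hat a$ form the root system dual to $R$. Let $\hat G$ be the simply connected group with this root system. Its maximal torus $\hat T$ has Lie algebra $\s$. Let $Y^\vee=\hat G/\hat P$, where $\hat P$ has Weyl group $W_P$. The cases where $Y$ has Picard number one are as follows, with $1\le k\le n$.
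\[
\begin{array}{c|c|c}
X&Y&Y^\vee\\ \hline
\Fl(k,2n-k;2n)&\IG(k,2n)&\OG(k,2n+1)\\
\Fl(k,2n+1-k;2n+1)&\OG(k,2n+1)&\IG(k,2n)\\
\OG(k,2n+2)&\OG(k,2n+1)&\IG(k,2n)\\
E_6/P_2,\ P_4,\ P_{3,5},\ P_{1,6}&F_4/P_1,\ P_2,\ P_3,\ P_4&F_4/P_4,\ P_3,\ P_2,\ P_1\\
D_4/P_{1,3,4},\ P_2&G_2/P_1,\ P_2&G_2/P_2,\ P_1
\end{array}
\]

Curve classes are coroots modulo those of the Levi subgroup. Averaging over $\sigma$ therefore gives a surjection $\beta\mapsto\bar\beta$ from $H_2(X,\Z)$ onto
\[
\Lambda:=H_2(Y^\vee,\Z)\subset H_2(X,\Q)^\sigma .
\]
By the description of $\hat b$ as a sum of roots,
\begin{equation}\label{e:c1}
c_1(X)\cdot d=c_1(Y^\vee)\cdot d=\sum_{b\in N}\langle\hat b,d\rangle\qquad(d\in\Lambda).
\end{equation}
We denote this number by $|d|$.

The Borel presentation depends only on $\s$, $W$ and $W_P$. It gives an identification
\[
H:=H_S^*(Y)=H^*_{\hat T}(Y^\vee),
\]
compatible with the action of $W$ and with restriction to the fixed points $W/W_P$.

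\begin{lemma}\label{l:scale}
Let $F\subset Y$ be the closure of the orbit of a fixed point $p$ under $B^\sigma$ or $P^\sigma$, and let $F^\vee\subset Y^\vee$ be the corresponding Schubert variety. Then
\[
[F^\vee]=\Big(\prod_{b\ \mathrm{normal}}c_b\Big)[F],\qquad
\int_F=\Big(\prod_{b\ \mathrm{tangent}}c_b\Big)\int_{F^\vee},
\]
where $b$ runs over the weights normal, respectively tangent, to $F$ at $p$.
\end{lemma}

\begin{proof}
Up to a scalar, $[F]$ is the only class of its degree vanishing at all fixed points outside $F$. The same holds for $[F^\vee]$, and the scalar is read off at $p$. By localization, $\int_Y=(\prod_{b\in N}c_b)\int_{Y^\vee}$. This gives the second formula.
\end{proof}

\begin{lemma}\label{l:classical}
Restriction $H^*(X)\to H^*(Y)$ is surjective, and its kernel is the ideal generated by the classes $\xi-\sigma^*\xi$.
\end{lemma}

\begin{proof}
Let $U$ be the Weyl group of $G$ or of $P$. The quotient $\t/U$ is an affine space on which $\sigma$ acts linearly in suitable coordinates, so its fixed scheme is an affine space. Order $\C$ lexicographically. The dominant elements of $\t$ form a $\sigma$-stable strict fundamental domain for $U$, and those in $\s$ form one for $U^\sigma$. Hence $\s/U^\sigma\to(\t/U)^\sigma$ is bijective. Since its target is normal, it is an isomorphism. Apply this to both groups $U$ in the Borel presentation of $H^*(X)$.
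\end{proof}

By Nakayama's lemma and averaging, $H_S^*(X)^\sigma\to H$ is also surjective.

\subsection{Quantum cohomology}

We write $\hat q^d$ for the quantum parameters of $Y^\vee$. For a formal parameter $u\in H$, define an operator $\hat\Omega(u)$ on $H$ by
\[
\int_{Y^\vee}\hat\Omega(u)\gamma\cdot\gamma'=\sum_{(n,d)\ne(0,0)}\frac{\hat q^d}{n!}\,\langle\gamma,\gamma',u,\dots,u\rangle_{0,n+2,d}.
\]
It encodes the equivariant genus zero invariants of $Y^\vee$. Its derivative $\partial_\gamma\hat\Omega(u)$ is the big quantum product $\gamma\hstar_u$. The fundamental class axiom gives $\hat\Omega(u)1=u$.

Let $D$ be the equivariant first Chern class of $X$. Its restriction to $H$, also written $D$, is the equivariant first Chern class of $Y^\vee$. Let $\theta$ be the derivation that multiplies a quantum monomial of degree $d$ by $|d|$. The divisor axiom reads
\begin{equation}\label{e:divhat}
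D\hstar_u=D+\theta\hat\Omega(u).
\end{equation}

We write $\star_\tau$ for the $S$-equivariant big quantum product of $X$ at a formal point $\tau\in H_S^*(X)^\sigma$, with a curve of class $\beta$ weighted by $q^{\bar\beta}$. Thus $\sigma^*$ is an automorphism of $\star_\tau$. We denote by $t$ the coordinates of $\tau$ in the basis of orbit sums of Schubert classes.

\section{Symmetric curves and the dual flag variety}

\subsection{The twisted sector}

We identify $\langle\sigma\rangle$ with $\mu_r$ by $\sigma\mapsto\zeta$.

\begin{defn}
Let $\M_n(d)$ be the stack of $\mu_r$-equivariant genus zero stable maps $f:C\to X$ of class $rd$, with the following markings. There are two fixed points $0$ and $\infty$, and $\zeta$ acts on $T_0C$ by $\zeta$. There are $n$ further points $z_1,\dots,z_n$ with disjoint free orbits. The action is required to be free away from $0$, $\infty$ and the nodes, and balanced at the nodes. We call $d$ the \emph{degree} of $f$.
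\end{defn}

There are evaluation maps $\ev_0,\ev_\infty$ to $Y$ and $\ev_1,\dots,\ev_n$ to $X$. Passing to $[C/\mu_r]$ makes $\M_n(d)$ an \'etale cover, of degree $r^n$, of the stack of twisted stable maps to $[X/\mu_r]$ with two twisted and $n$ untwisted markings \cite{ACV,AGV}. In particular it is a proper Deligne--Mumford stack. Note that $\M_1(0)=Y$ and that $\M_0(0)$ is empty.

\begin{lemma}\label{l:moduli}
The stack $\M_n(d)$ is empty unless $d\in\Lambda$. It is smooth of pure dimension $\dim Y+|d|+n-1$, and the maps with irreducible domain are dense in it. The same holds with $X$ replaced by the full flag variety of a group $G_a$.
\end{lemma}

\begin{proof}
Since $H^1(C,f^*TX)=0$, the stack is smooth over the stack of twisted curves. This gives smoothness and density, so we may take $C=\P^1$.

Consider an equivariant line bundle of degree $e$ on $\P^1$. Suppose that $\zeta$ acts on its fibres at $0$ and $\infty$ by $\zeta^i$ and $\zeta^{-j}$, with $0\le i,j<r$. Its invariant Euler characteristic is $1+(e-i-j)/r$. The eigenvalues of $\sigma$ on $TX$ are constant along $Y$. So over an equivariant splitting of $f^*TX$ the numbers $i+j$ add up to $r\operatorname{codim}Y$. It follows that $H^0(f^*TX)^{\mu_r}$ has dimension $\dim Y+|d|$. Adding the $z_i$ and dividing by the scaling of $\P^1$ gives the dimension formula.

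The line bundle of a $\sigma$-fixed fundamental weight can be linearized with trivial action along $Y$, so its degree on $C$ is divisible by $r$. The other simple coroots lie in orbits of size $r$, and $f_*[C]$ is $\sigma$-invariant. Hence $d\in\Lambda$.
\end{proof}

Define operators on $H[[q,t]]$, for $\xi\in H_S^*(X)$, by
\begin{align*}
\Omega(\tau)\gamma&=\sum_{n,d}\frac{r^{1-n}q^d}{n!}\,(\ev_\infty)_*\big(\ev_0^*\gamma\cdot\ev_1^*\tau\cdots\ev_n^*\tau\big),\\
A_\xi\gamma&=\sum_{n,d}\frac{r^{-n}q^d}{n!}\,(\ev_\infty)_*\big(\ev_0^*\gamma\cdot\ev_1^*\xi\cdot\ev_2^*\tau\cdots\ev_{n+1}^*\tau\big).
\end{align*}
The push-forwards are from $\M_n(d)$ and $\M_{n+1}(d)$ respectively. For invariant $\xi$ we have $A_\xi=\partial_\xi\Omega$. Replacing $z_1$ by $\zeta z_1$ shows that $A_{\sigma^*\xi}=A_\xi$. Modulo $(q,t)$, the operator $A_\xi$ is cup product with $\xi|_Y$.

We use the associativity, unit and divisor axioms of orbifold Gromov--Witten theory \cite{CR,AGV,Ts}, in their torus-equivariant form. They give the following.

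\begin{proposition}\label{p:axioms}
For $\xi,\eta\in H_S^*(X)^\sigma$ we have
\[
A_\xi A_\eta=A_{\xi\star_\tau\eta},\qquad A_1=\mathrm{id},\qquad A_D=D+\theta\Omega .
\]
\end{proposition}

\begin{proof}
The untwisted sector of $[X/\mu_r]$ is $H_S^*(X)^\sigma$. A genus zero twisted stable map with only untwisted markings lifts to $X$, so the product on this sector at $\tau$ is $\star_\tau$. Multiplication by $\xi$ preserves the sector $H$ of $\sigma$. The moduli stacks are unobstructed, so this multiplication is $A_\xi$ times a constant independent of $n$ and $d$. The constant is $1$, as one sees by taking $\xi=1$ and $q=t=0$. The three identities are now the three axioms.
\end{proof}

\subsection{Statement}

Define a character $\kappa$ of $\Lambda$ by
\begin{equation}\label{e:kappa}
\kappa^d=2^{-\epsilon(d)}\prod_{b\in N}c_b^{\langle\hat b,d\rangle}.
\end{equation}
The product is well defined, because the sum of the $\hat b$, $b\in N$, of a given type is $W_P$-invariant. We set $\epsilon=0$ unless $G$ has type $A_{2n}$. In that case $\hat G=Sp_{2n}$ and $\epsilon(d)=\langle\hat\omega_k,d\rangle$, where $k$ is the largest node outside the Levi subgroup of $\hat P$ and $\hat\omega_k$ is its fundamental weight. From now on we identify
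\[
\hat q^d=\kappa^dq^d .
\]

\begin{theorem}\label{t:main}
Put $\varphi(\tau)=\Omega(\tau)1$ and $\Phi_\tau(\xi)=A_\xi1$.
\begin{enumerate}
\item The map $\varphi:H_S^*(X)^\sigma\to H$ is a formal submersion with $\varphi(0)=0$, and
\begin{equation}\label{e:main}
\Omega(\tau)=\hat\Omega(\varphi(\tau)).
\end{equation}
\item The map $\Phi_\tau$ is a surjective homomorphism of big quantum cohomology rings
\[
\big(H_S^*(X)[[q,t]],\star_\tau\big)\longrightarrow\big(H^*_{\hat T}(Y^\vee)[[q,t]],\hstar_{\varphi(\tau)}\big),
\]
and $A_\xi=\Phi_\tau(\xi)\hstar_{\varphi(\tau)}$ for every $\xi\in H_S^*(X)$.
\item For every $\xi\in H_S^*(X)$ we have the twining formula
\[
\Tr\big(\sigma^*\circ(\xi\star_\tau)\big)=\Tr\big(\Phi_\tau(\xi)\hstar_{\varphi(\tau)}\big).
\]
\end{enumerate}
\end{theorem}

A formal submersion has a right inverse. So \eqref{e:main} expresses all genus zero invariants of $Y^\vee$ through symmetric curves in $X$. Everything is polynomial in the equivariant parameters, which may therefore be set to zero.

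\subsection{Two-point invariants}

In this subsection we prove \eqref{e:main} at $\tau=0$. For $a\in N$ put
\[
I_a=\{b\in N: s_ab\notin N\},\qquad O_a=K\cdot(o,s_ao)\subset Y\times Y .
\]
The tangent weights of the orbit $P^\sigma s_ao$ at $s_ao$ are the $-s_ab$ with $b\in I_a$. Thus $\dim O_a=\dim Y+|I_a|$. The point $s_ao$ determines $a$, and $O_a=O_{a'}$ exactly when $a'\in W_Pa$. Call $a$ \emph{quantum} if $|I_a|=|\hat a^\vee|-1$, and call the class of $\hat a^\vee$ in $\Lambda$ the degree of $a$.

\begin{lemma}\label{l:roots}
If $a$ is quantum of degree $d$, then
\[
\prod_{b\in I_a}c_b=\begin{cases}\kappa^d&\text{if $a$ has type \rm I},\\ \kappa^d/r&\text{if $a$ has type {\rm II} or {\rm III}.}\end{cases}
\]
\end{lemma}

\begin{proof}
The reflection $s_a$ permutes $N\setminus I_a$, preserves types, and changes the sign of $\langle\hat b,\hat a^\vee\rangle$. So in \eqref{e:c1} and \eqref{e:kappa}, evaluated at $\hat a^\vee$, we may replace $N$ by $I_a$.

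If $b\in N$ and $\langle\hat b,\hat a^\vee\rangle\le0$, then $s_ab\in N$. Hence $\langle\hat b,\hat a^\vee\rangle\ge1$ on $I_a$, with value $2$ at $b=a$. Since $a$ is quantum,
\begin{equation}\label{e:one}
\langle\hat b,\hat a^\vee\rangle=1\quad\text{for all }b\in I_a\setminus\{a\}.
\end{equation}
It follows that $\prod_{b\in I_a}c_b=2^{\epsilon(d)}\kappa^d/c_a$. This proves the lemma unless $G$ has type $A_{2n}$.

In that case $r=2$, and we need $\epsilon(d)=1$ in type III and $\epsilon(d)=0$ in type II. Write the positive roots of $Sp_{2n}$ as $2e_i$ (type III) and $e_i\pm e_j$ with $i<j$ (type II). Then $\hat\omega_k=e_1+\dots+e_k$, and $a\in N$ forces $i\le k$. So $\epsilon(d)=1$ in type III. Suppose $\hat a=e_i\pm e_j$ and $\epsilon(d)\ne0$. Then the sign is $+$, or $j>k$. In both cases the root $b$ with $\hat b=2e_i$ lies in $I_a$ and has $\langle\hat b,\hat a^\vee\rangle=2$. This contradicts \eqref{e:one}.
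\end{proof}

For $a\in N$ the orbit $X_a=G_ao$ is the full flag variety of $G_a$. Its fixed locus $Y_a$ is a projective line, with $S$-fixed points $o$ and $s_ao$.

\begin{lemma}\label{l:rankone}
Every symmetric map $f:\P^1\to X_a$ of degree $\hat a^\vee$ has $f(0)\neq f(\infty)$. Up to scaling of $\P^1$, exactly one such map $f_a$ has $f_a(0)=o$ and $f_a(\infty)=s_ao$. Its automorphism group has order $r$ in type {\rm I} and is trivial otherwise.
\end{lemma}

\begin{proof}
In type I these maps are $z\mapsto g(z^r)$, with $g:\P^1\to X_a$ an isomorphism. In type II such a map is determined by its first component, which can be any isomorphism $\P^1\to\P^1$. The claims follow in these two cases.

In type III, $f$ has bidegree $(1,1)$ in the variety of flags in $\P^2$, so it is an embedding. Suppose it joins the opposite flags $o=(p,l)$ and $s_ao=(p',l')$. Its point moves along the line $pp'$, and its line moves in the pencil through $l\cap l'$. This determines the curve: it is the closure of the orbit of $o$ under the lowest root subgroup of $SL_3$. The pinned involution acts on that subgroup by $-1$, so the curve is symmetric.
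\end{proof}

\begin{proposition}\label{p:push}
For $d\ne0$,
\[
(\ev_0,\ev_\infty)_*[\M_0(d)]=\sum_a\frac{[\overline{O_a}]}{|\Aut f_a|},
\]
where $a$ runs over representatives of the $W_P$-orbits of quantum roots of degree $d$. For $\overline M_{0,2}(Y^\vee,d)$ the same formula holds with $\hat G$-orbits and with all coefficients equal to $1$.
\end{proposition}

\begin{proof}
Let $\M'$ be a connected component of $\M_0(d)$. It is irreducible and $K$-stable, so its image is the closure of one $K$-orbit $O$. It contributes only if its fibres over $O$ are finite, which we now assume. These fibres contain no reducible curve. Otherwise the $K$-stable locus of reducible curves would dominate $O$, and so have the dimension of $\M'$.

Choose an $S$-fixed point $(o,p)\in O$ and a map $f$ in the fibre over it. The connected group $S$ acts on this finite fibre, so $f(\P^1)$ is $S$-stable. It is therefore fixed pointwise by a subtorus of codimension one. The component through $o$ of the fixed locus of that subtorus is the orbit of its centralizer. Hence $f(\P^1)\subset X_a$ for some $a\in N$.

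Let $j\hat a^\vee$ be the degree of $f$ in $X_a$. By Lemma~\ref{l:moduli}, $j$ is a positive integer and the symmetric curves of this degree in $X_a$ form a smooth stack of dimension $2j$. Fixing both ends in $Y_a$ leaves a family through $f$ of dimension at least $2j-2$. Finiteness forces $j=1$. By Lemma~\ref{l:rankone}, $p=s_ao$ and $f=f_a$. So $O=O_a$, and $\dim\M'=\dim O_a$ says that $a$ is quantum.

Conversely, let $a$ be quantum of degree $d$. The component containing $f_a$ has dimension $\dim O_a$, and its image contains $O_a$. So it is generically finite over $\overline{O_a}$. Since $s_ao$ determines $a$, the argument above shows that $f_a$ is the only point over $(o,s_ao)$ in any component that is generically finite over $\overline{O_a}$. By homogeneity the map is \'etale over $O_a$, so its degree is $1/|\Aut f_a|$.

The same argument applies to $Y^\vee$ with $r=1$. There each $X_a$ is a projective line and $f_a$ is an isomorphism onto it.
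\end{proof}

\begin{corollary}\label{c:zero}
We have $\Omega(0)=\hat\Omega(0)$.
\end{corollary}

\begin{proof}
Let $Z_a$ and $\hat Z_a$ be the operators on $H$ defined by $\overline{O_a}$ and by the corresponding orbit closure in $Y^\vee\times Y^\vee$. The orbit $O_a$ is stable under exchange of the factors. So the value of $Z_a\gamma$ at $wo$ is the integral of $\gamma$ over $w\,\overline{P^\sigma s_ao}$, and likewise for $\hat Z_a$. Lemma~\ref{l:scale} gives $Z_a=(\prod_{b\in I_a}c_b)\hat Z_a$. By Lemmas~\ref{l:roots} and~\ref{l:rankone},
\[
\frac r{|\Aut f_a|}\,Z_a=\kappa^d\hat Z_a
\]
for each quantum root $a$ of degree $d$. Multiply by $q^d$ and sum, using Proposition~\ref{p:push}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}

By Corollary~\ref{c:zero}, $\varphi(0)=\hat\Omega(0)1=0$. So $\Omega':=\hat\Omega(\varphi(\tau))$ is a well-defined power series. It satisfies
\[
\Omega'(0)=\Omega(0),\qquad \Omega'1=\varphi=\Omega1 .
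\]
For invariant $\xi$, Proposition~\ref{p:axioms} gives
\begin{equation}\label{e:comm}
[\partial_\xi\Omega,\ D+\theta\Omega]=0 .
\end{equation}
By the chain rule and \eqref{e:divhat},
\[
\partial_\xi\Omega'=(\partial_\xi\varphi)\hstar_\varphi,\qquad D+\theta\Omega'=(D+\theta\varphi)\hstar_\varphi .
\]
So $\Omega'$ also satisfies \eqref{e:comm}.

Suppose that $\Omega\neq\Omega'$. Let $\Delta$ be the part of $\Omega-\Omega'$ of lowest degree $j\geq1$ in $t$. Subtract the two equations \eqref{e:comm} and take the terms of degree $j-1$. As $\theta$ preserves the degree in $t$, we get
\[
[\partial_\xi\Delta,\ E]=0,\qquad E:=D+\theta\Omega(0).
\]
Also $(\partial_\xi\Delta)1=0$, so $\partial_\xi\Delta$ kills all the vectors $E^i1$. At $q=0$ these vectors are the powers of $D$. The class $D$ is ample, so it takes distinct values at the fixed points of $Y^\vee$. By the Vandermonde determinant, the $E^i1$ span $H[[q]]$ over the fraction field of $H_S^*(\mathrm{pt})[[q]]$. Hence $\partial_\xi\Delta=0$ for all $\xi$, a contradiction. This proves \eqref{e:main}. Modulo $(q,t)$ the differential of $\varphi$ is restriction to $Y$, which is surjective. This proves (1).

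Differentiating \eqref{e:main} gives $A_\xi=\Phi_\tau(\xi)\hstar_\varphi$ for invariant $\xi$. The same then holds for all $\xi$, because $A_{\sigma^*\xi}=A_\xi$. Surjectivity of $\Phi_\tau$ follows from (1). For (2) it remains to show that $\xi\mapsto A_\xi$ is multiplicative on all classes, and not only on invariant ones.

Extend scalars to $\mathbb K[[q,t]]$, where $\mathbb K$ is the fraction field of $H_S^*(\mathrm{pt})$. By localization and lifting of idempotents, $\star_\tau$ has a basis of orthogonal idempotents $e_p$, indexed by $p\in X^S$. They are permuted by $\sigma^*$ according to the action of $\sigma$ on $X^S$. If $p\notin Y$, the sum of the orbit of $e_p$ is an invariant idempotent. It acts on $H$ by a projector that vanishes modulo $(q,t)$, and so is zero. This projector equals $rA_{e_p}$, so $A_{e_p}=0$. If $p\in Y$, then $e_p$ is invariant. By Proposition~\ref{p:axioms} the $A_{e_p}$, $p\in Y^S$, are orthogonal projectors, and they have rank one since this is so modulo $(q,t)$. This proves (2). Finally, for $\xi=e_p$ both sides of (3) equal $1$ if $p\in Y$ and $0$ otherwise. \qed

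\section{Relations and positivity in quantum cohomology}

In this section and the next, the equivariant parameters are zero. Let $n\ge1$, and apply Kleiman's theorem \cite{Kl} to the map $\M_n(d)\to X^n\times Y^2$ and the group $G^n\times K^2$. By Lemma~\ref{l:moduli}, the integral over $\M_n(d)$ of a product of Schubert classes is the number of tuples $(f,z_2,\dots,z_n)$ with the following property. The map $f:\P^1\to X$ is symmetric of degree $d$, and it sends $z_1=1,z_2,\dots,z_n,0,\infty$ to general translates of the given Schubert varieties. In particular $\Omega$ and $\varphi$ have non-negative coefficients in the Schubert bases.

Let $QH^*(X)$ be the small quantum ring with all its parameters, on which $\sigma$ also acts. Write $X_v$ and $Y_w$ for Schubert varieties, and $Y^w$ for the Poincar\'e dual of $Y_w$. Let $n_d(v,w)$ be the number of symmetric maps of degree $d$ with $f(1)$ in a general translate of $X_v$ and $f(\infty)$ in a general translate of $Y^w$. We set it to zero unless $\operatorname{codim}X_v=\operatorname{codim}Y_w+|d|$.

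\begin{theorem}\label{t:small}
The formulas
\[
\Phi(q^\beta)=q^{\bar\beta},\qquad \Phi([X_v])=\sum_{w,d}n_d(v,w)\,q^d\,[Y_w]
\]
define an isomorphism of graded rings
\[
QH^*(X)\big/\big(\xi-\sigma^*\xi:\xi\in QH^*(X)\big)\ \cong\ QH^*(Y^\vee).
\]
Each $\Phi([X_v])$ is a non-negative combination of the classes $\hat q^d[Y_w^\vee]$.
\end{theorem}

\begin{proof}
This is the homomorphism $\Phi_0$ of Theorem~\ref{t:main}, and it kills the elements $\xi-\sigma^*\xi$. The induced map from the quotient is a map of finitely generated graded modules over the ring of quantum parameters of $Y^\vee$. Its target is free. By Lemma~\ref{l:classical} it is an isomorphism modulo these parameters, so it is an isomorphism by Nakayama's lemma. Positivity follows from Lemma~\ref{l:scale} and $\kappa^d>0$.
\end{proof}

\begin{corollary}
Give the quantum parameters of $X$ a $\sigma$-invariant value $q$, and those of $Y^\vee$ the value $\kappa q$.
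\begin{enumerate}
\item If $QH^*(X)$ is semisimple at this value, then so is $QH^*(Y^\vee)$.
\item Every eigenvalue of $c_1(Y^\vee)\hstar$ is an eigenvalue of $c_1(X)\star$. For positive $q$ the two operators have the same spectral radius.
\end{enumerate}
\end{corollary}

\begin{proof}
The map $\Phi$ is surjective, and $\Phi(c_1(X))=c_1(Y^\vee)$ because all quantum parameters have degree at least two. This gives everything but the last claim. For positive $q$, both operators have irreducible non-negative matrices in the Schubert bases \cite{CL}. Compose the Perron--Frobenius eigenfunctional of $c_1(Y^\vee)\hstar$ with $\Phi$. The result is a non-zero, non-negative eigenfunctional of $c_1(X)\star$, so its eigenvalue is the spectral radius.
\end{proof}

\begin{remark}
The constants can be checked in small cases. For $X=\Gr(2,4)$, formula \eqref{e:kappa} gives $\kappa=4$, as in the introduction. For $X=\Fl(1,2;3)$ and $Y^\vee=\P^1$ it gives $\kappa=8$. Both Schubert divisors $x_1,x_2$ map to $h/2$, and the relation $x_1^2-x_1x_2+x_2^2=q_1+q_2$ becomes $h^2=8q$.
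\end{remark}

\section{The Lagrangian Grassmannian}

Let $m\ge2$, and let $V\oplus\C e$ be an orthogonal sum of non-degenerate quadratic spaces, with $\dim V=2m+1$. Take $X=\OG(m,V\oplus\C e)$, and let $\sigma$ be the reflection in $e$. Then $Y=\OG(m,V)$ and $Y^\vee=\LG(m)$.

Each $L\in X$ lies in a unique maximal isotropic subspace $L^+$ of a fixed family. The map $\pi(L)=L^+\cap V$ is a retraction of $X$ onto $Y$. Schubert varieties in $Y$ and $Y^\vee$ are indexed by strict partitions $\lambda$ with $\lambda_1\le m$, and each $\pi^{-1}(Y_\lambda)$ is a Schubert variety of $X$. Let $\ell(\lambda)$ be the number of parts of $\lambda$.

\begin{theorem}
Suppose $|\lambda|+|\mu|+|\nu|=m(m+1)/2+d(m+1)$. Let $n_d(\lambda,\mu,\nu)$ be the number of symmetric maps $\P^1\to X$ of degree $d$ that send $1,0,\infty$ to general translates of $\pi^{-1}(Y_\lambda)$, $Y_\mu$, $Y_\nu$. Then
\[
\langle\lambda,\mu,\nu\rangle_d^{\LG(m)}=2^{\ell(\lambda)+\ell(\mu)+\ell(\nu)-m-2d}\;n_d(\lambda,\mu,\nu).
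\]
\end{theorem}

\begin{proof}
We first show that $\Phi(\pi^*\gamma)=\gamma$ for $\gamma\in H^*(Y)$. Let $f:\P^1\to X$ be symmetric of degree $d>0$. The pull-back of the tautological bundle has degree $-2d$. The group $\mu_2$ acts trivially on its fibres at $0$ and $\infty$, since these lie in $V$. So it descends to a bundle of degree $-d$ on $\P^1/\mu_2$, all of whose summands have degree at most zero. At least $m-d$ summands are therefore trivial. Thus the spaces $f(z)$ share a subspace of dimension at least $m-d$. It lies in $f(\infty)\subset V$, so
\[
\dim\big(\pi f(1)\cap f(\infty)\big)\ge m-d .
\]
The pairs in $Y\times Y$ that meet in dimension $m-j$ form a variety of dimension $\dim Y+jm-\binom j2$. So the image of $\M_1(d)$ under $(\pi\ev_1,\ev_\infty)$ has dimension at most $\dim Y+dm$. This is less than $\dim\M_1(d)=\dim Y+d(m+1)$. Hence only $d=0$ contributes to $\Phi(\pi^*\gamma)$, which proves the claim.

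By Theorem~\ref{t:main}, $n_d(\lambda,\mu,\nu)$ is the coefficient of $q^d$ in
\[
\int_Y\big([Y_\lambda]\hstar[Y_\mu]\big)\cdot[Y_\nu].
\]
The short roots of $K=\mathrm{Spin}_{2m+1}$ have $c_a=2$, and the long roots have $c_a=1$. So $[Y^\vee_\lambda]=2^{\ell(\lambda)}[Y_\lambda]$, $\int_Y=2^m\int_{Y^\vee}$ and $\hat q=4q$. The formula follows.
\end{proof}

\section{The connection and the Landau--Ginzburg model}

We return to equivariant cohomology. Let $\psi$ be the cotangent class of the quotient curve $C/\mu_r$ at $0$. Define $L(\tau)$ to be the identity plus the series obtained from that of $\Omega(\tau)$ by inserting $(\hbar-\psi)^{-1}$, expanded in $\hbar^{-1}$. Define $\hat L(u)$ from $\hat\Omega(u)$ in the same way. These are the fundamental solutions of the two quantum connections.

\begin{corollary}
We have $L(\tau)=\hat L(\varphi(\tau))$.
\end{corollary}

\begin{proof}
The topological recursion relation and the divisor equation \cite{Ts} give $\hbar\partial_\xi L=(\partial_\xi\Omega)L$ and $\hbar\partial_DL=\hbar\theta L+LD$. Hence
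\[
\hbar\,\theta L=(D+\theta\Omega)L-LD .
\]
By the same relations for $Y^\vee$, the chain rule and \eqref{e:main}, $\hat L(\varphi(\tau))$ satisfies this equation too. At $q=0$ both series equal $\exp(\tau|_Y/\hbar)$. If $q^d\Delta$ is a lowest term of their difference, then $\hbar|d|\Delta=[D,\Delta]$. Since $\Delta$ is a power series in $\hbar^{-1}$, this forces $\Delta=0$.
\end{proof}

At $\tau=0$, Theorem~\ref{t:main} identifies the quantum connection on the twisted sector, in the divisor directions, with the small quantum connection of $Y^\vee$. Chow \cite{Ch2} proved that, after inverting the quantum parameters, the small equivariant quantum $D_\hbar$-module of any flag variety is isomorphic to the Brieskorn lattice of Rietsch's mirror. The mirror of $Y^\vee$ is built from the Langlands dual of $\hat G$, which is isogenous to $K$, and it lives on an open subvariety of $Y$. We obtain the following.

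\begin{corollary}
After inverting $q$, the small equivariant quantum $D_\hbar$-module of the twisted sector $H_S^*(Y)$ is the Brieskorn lattice of Rietsch's Landau--Ginzburg model on an open subvariety of $Y$ itself, with parameter $\kappa q$.
\end{corollary}

For $X=\OG(m,2m+2)$ the superpotential of this model is the function $W_t$ of \cite{PR} on $\OG(m,2m+1)$, with $e^t=4q$.

\end{document}
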